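\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The second moment of Dirichlet twists in degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_4$ over $\mathbb{Q}$. We prove an asymptotic formula for the mean square of $L(\frac12+it,\pi\otimes\chi)$, where $\chi$ ranges over the primitive Dirichlet characters of conductor at most $Q$ and prime to that of $\pi$, and $t$ ranges over a short interval. The interval only has to be long compared with the mean spacing of the zeros. The result is unconditional; in particular, the generalized Ramanujan conjecture is not assumed. The same proof evaluates the fourth moment of the Dirichlet twists of any holomorphic or Maass newform. At the central point itself, we obtain an upper bound that is twice the conjectured main term.
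\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are about $Q^2$ primitive Dirichlet characters of conductor at most $Q$, and the large sieve bounds their mean values sharply for sums of length up to $Q^2$. Using this, Huxley \cite{Hu} proved that
\begin{equation}\label{huxley}
\sum_{q\le Q}\ \sums_{\chi \bmod q}|L(\tfrac12,\chi)|^{2k}\ll Q^2(\log Q)^{k^2},\qquad k=1,2,3,4,
\end{equation}
where the star restricts the sum to primitive characters. The case $k=4$ is the last one within reach, since a twisted $L$-function of degree $k$ is a sum of about $Q^{k/2}$ terms.

Asymptotic formulae are harder to obtain. Conrey, Iwaniec and Soundararajan \cite{CIS1,CIS2} developed the asymptotic large sieve and evaluated the sixth moment, with an additional average over a short piece of the critical line. Chandee and Li \cite{CL} did the same for the eighth moment under the generalized Riemann hypothesis. Later, Chandee, Li, Matom\"aki and Radziwi\l\l\ removed that hypothesis \cite{CLMR}, and they removed the average over the critical line from the sixth moment \cite{CLMR6}.

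The same questions can be asked about the twists of a cuspidal automorphic representation $\pi$ of $\GL_n$. For $n=2$, the second moment is understood even for a single prime modulus; see \cite{BFKMMS}. The asymptotic large sieve was applied in degrees two and three in \cite{CIS1,CIS3}. For $n=4$, Radziwi\l\l\ and Yang \cite{RY}, following Luo \cite{Luo}, evaluated a first moment over a suitable set of moduli and deduced that infinitely many central values are nonzero. For the second moment, Jiang, L\"u, Thorner and Wang \cite[Proposition 6.3]{JLTW} proved the analogue
\begin{equation}\label{jltw}
\sum_{q\le Q}\ \sums_{\chi \bmod q}|L(\tfrac12,\pi\otimes\chi)|^{2}\ll_\pi Q^2(\log Q)^{2}
\end{equation}
of \eqref{huxley} without assuming the generalized Ramanujan conjecture (GRC). The expected order is $Q^2\log Q$. To our knowledge, no asymptotic formula for the second moment has been proved for any cuspidal $\pi$ on $\GL_4$, with or without an average over the critical line.

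In this paper, we prove such a formula for every $\pi$. Let $\mathfrak F_n$ be the set of cuspidal automorphic representations of $\GL_n(\mathbb A_{\mathbb Q})$ whose central character has finite order. Let $\mathfrak A$ consist of the elements of $\mathfrak F_4$ and the isobaric sums $\pi\boxplus\pi'$ with $\pi,\pi'\in\mathfrak F_2$. For $\Pi\in\mathfrak A$, let $q_\Pi$ be the conductor, let $\lambda(m)$ be the Dirichlet coefficients of $L(s,\Pi)$, and let $\kappa$ be the order of the pole of $L(s,\Pi\times\widetilde\Pi)$ at $s=1$. Thus $\kappa=1$ if $\Pi$ is cuspidal, $\kappa=2$ if $\pi\ne\pi'$, and $\kappa=4$ if $\pi=\pi'$. Put
\[
g(k)=\prod_{p\mid k}\frac{1-p^{-1}}{(1-p^{-2})^2},\qquad
a_\Pi=\lim_{s\to1^+}(s-1)^\kappa\sum_{m\ge1}\frac{|\lambda(m)|^2g(mq_\Pi)}{m^s},\qquad
c_\Pi=\frac{2^\kappa a_\Pi}{\kappa!\,\zeta(2)^2}.
\]
The limit exists and is positive by Lemma \ref{lem:RS}.

\begin{theorem}\label{thm:main}
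Fix $\Pi\in\mathfrak A$. If $Q\ge100$ and $I\subseteq[-1,1]$ is an interval of length $h\ge1/\log Q$, then
\begin{multline*}
\sum_{\substack{q\le Q\\(q,q_\Pi)=1}}\ \sums_{\chi\bmod q}\frac1h\int_I|L(\tfrac12+it,\Pi\otimes\chi)|^2\,dt\\
=c_\Pi Q^2(\log Q)^\kappa\Big(1+O_\Pi\Big(\frac1{\sqrt{h\log Q}}+\frac{\log\log Q}{\sqrt{\log Q}}\Big)\Big).
\end{multline*}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item The main term is the leading term predicted by the recipe in \cite{CFKRS}.
\item The zeros of these $L$-functions have mean spacing of order $1/\log Q$. Theorem \ref{thm:main} is an asymptotic formula as soon as $h\log Q\to\infty$. We are not able to remove the average over $t$ entirely; see Corollary \ref{cor:point} for what we prove at a single point.
\item Isobaric sums with a constituent on $\GL_1$ are not covered. Some of their twists have poles, which produce further main terms, as in \cite{CLMR}.
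\end{enumerate}
\end{remark}

Most of the second moment comes from a Dirichlet polynomial whose length is slightly less than $Q^2$. Fix a smooth function $V\colon(0,\infty)\to[0,1]$ with $V(x)=1$ for $x\le\frac12$ and $V(x)+V(1/x)=1$ for all $x$, and define
\[
A_N(s,\chi)=\sum_{m\ge1}\frac{\lambda(m)\chi(m)}{m^s}V\Big(\frac mN\Big).
\]
Let $\phi^*(q)$ be the number of primitive characters modulo $q$. The next theorem says that only the diagonal terms contribute to the mean square of $A_N$.

\begin{theorem}\label{thm:ALS}
Fix $\Pi\in\mathfrak A$ and $A>0$. Let $\Psi$ be smooth and supported in $[\frac12,3]$, and write $\|\Psi\|=\max_{0\le j\le5}\sup|\Psi^{(j)}|$. If $Q\ge100$, $|t|\le1$ and $1\le N\le Q^2\exp(-5(\log\log Q)^2)$, then
\begin{multline*}
\sum_{(q,q_\Pi)=1}\Psi\Big(\frac qQ\Big)\sums_{\chi\bmod q}|A_N(\tfrac12+it,\chi)|^2\\
=\sum_{m\ge1}\frac{|\lambda(m)|^2}{m}V\Big(\frac mN\Big)^2\sum_{(q,mq_\Pi)=1}\Psi\Big(\frac qQ\Big)\phi^*(q)+O_{\Pi,A}\Big(\frac{\|\Psi\|Q^2}{(\log Q)^A}\Big).
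\end{multline*}
\end{theorem}

Our strategy is the one used for the eighth moment. As in \cite{CIS1}, we replace the congruence $m\equiv m'\pmod q$ by a congruence modulo the complementary divisor, which is smaller than $q$. As in \cite{CLMR}, the sums to these smaller moduli are bounded by the functional equation and the large sieve. The terms with $m$ close to $Q^2$ are discarded by an upper bound, a device going back to Soundararajan \cite{So} and earlier work of Heath-Brown.

Three points need attention in our setting. First, when $\Pi$ is cuspidal, the main term contains only one logarithm, so the discarded terms must be estimated with almost no loss. Second, we have no bound for $\lambda(m)$ by a divisor function. We use Rankin--Selberg theory instead, and we isolate all common factors in one mean value estimate for arithmetic progressions (Proposition \ref{prop:AP}), where the bounds of Luo, Rudnick and Sarnak suffice. Third, the average over $t$ is used only to remove the term that contains the root number. One integration by parts does this, which is why $I$ can be so short.

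Taking $\Pi=\pi\boxplus\pi'$ in Theorem \ref{thm:main} gives a fourth moment for $\GL_2$. It applies to holomorphic and Maass newforms of any level and nebentypus.

\begin{corollary}\label{cor:fourth}
Fix $\pi,\pi'\in\mathfrak F_2$. Let $I\subseteq[-1,1]$ have length $h$, where $h\log Q\to\infty$ as $Q\to\infty$. Then
\[
\sum_{\substack{q\le Q\\(q,q_\pi q_{\pi'})=1}}\ \sums_{\chi\bmod q}\frac1h\int_I|L(\tfrac12+it,\pi\otimes\chi)L(\tfrac12+it,\pi'\otimes\chi)|^2\,dt\sim c_{\pi\boxplus\pi'}Q^2(\log Q)^{\kappa},
\]
where $\kappa=4$ if $\pi=\pi'$ and $\kappa=2$ otherwise.
\end{corollary}

Finally, without any average over $t$, we obtain a bound of the conjectured order. For moduli prime to the conductor, it improves \eqref{jltw} by a factor of $\log Q$.

\begin{corollary}\label{cor:point}
Fix $\Pi\in\mathfrak A$. As $Q\to\infty$, we have uniformly for $|t|\le1$ that
\[
\sum_{\substack{q\le Q\\(q,q_\Pi)=1}}\ \sums_{\chi\bmod q}|L(\tfrac12+it,\Pi\otimes\chi)|^2\le(2+o(1))c_\Pi Q^2(\log Q)^\kappa.
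\]
\end{corollary}

\section{Properties of $L$-functions}

\subsection{Conventions}
We fix $\Pi\in\mathfrak A$. All implied constants may depend on $\Pi$ and $V$, and we may assume that $Q$ is large. The letter $p$ denotes a prime. For a Dirichlet series $D(s)$, we write $\overline D(s)=\overline{D(\bar s)}$.

\subsection{Standard $L$-functions}
For $\re s>1$, we have the absolutely convergent expansions
\[
L(s,\Pi)=\sum_{m\ge1}\frac{\lambda(m)}{m^s}=\prod_p\prod_{j=1}^4(1-\alpha_j(p)p^{-s})^{-1}.
\]
Put $\theta=\frac12-\frac1{17}$. By Luo, Rudnick and Sarnak \cite{LRS} and M\"uller and Speh \cite{MS}, every local factor of $L(s,\Pi)$, finite or infinite, is holomorphic for $\re s>\theta$. The same holds for the twists of $\Pi$ and $\widetilde\Pi$ by Dirichlet characters. In particular,
\begin{equation}\label{LRS}
|\alpha_j(p)|\le p^\theta,\qquad|\lambda(p^a)|\le(a+1)^3p^{a\theta}.
\end{equation}
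For $p\nmid q_\Pi$, the multisets $\{\alpha_j(p)^{-1}\}$ and $\{\overline{\alpha_j(p)}\}$ coincide.

\subsection{Rankin--Selberg $L$-functions}
Let $S$ be the set of primes dividing $6q_\Pi$, and put
\[
L^S(s,\Pi\times\widetilde\Pi)=\prod_{p\notin S}L_p(s),\qquad L_p(s)=\prod_{i,j=1}^4\big(1-\alpha_i(p)\overline{\alpha_j(p)}p^{-s}\big)^{-1}.
\]
This function is holomorphic for $\re s\ge\frac9{10}$ apart from a pole of order $\kappa$ at $s=1$, and it has polynomial growth in vertical strips; see \cite[Section 5.12]{IK} and \cite{GS}. Cauchy's identity gives
\begin{equation}\label{cauchy}
L_p(s)=\sum_\nu|s_\nu(\alpha_1(p),\dots,\alpha_4(p))|^2p^{-|\nu|s},
\end{equation}
where $\nu$ ranges over partitions and $s_\nu$ is the Schur polynomial. The partition with the single part $a$ contributes $|\lambda(p^a)|^2p^{-as}$.

For $p\notin S$, put $M_p=\prod_j\max(1,|\alpha_j(p)|)$. We claim that
\begin{equation}\label{mahler}
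\sum_{p\notin S}M_p^2\,p^{-9/5}<\infty.
\end{equation}
If $\Pi=\pi\boxplus\pi'$, then $M_p\le p^{7/32}$ by the bound of Kim and Sarnak \cite[Appendix 2]{Kim}, and \eqref{mahler} follows. Suppose that $\Pi$ is cuspidal. Landau's inequality for the Mahler measure of a polynomial gives
\[
M_p^2\le2+2|\lambda(p)|^2+|e_2(p)|^2,\qquad e_2(p)=\sum_{i<j}\alpha_i(p)\alpha_j(p).
\]
Kim \cite{Kim} proved that the numbers $e_2(p)$ for $p\notin S$ are the Hecke eigenvalues of an isobaric sum of unitary cuspidal representations, of total degree six. Hence $\sum_{p\notin S} M_p^2p^{-\sigma}$ converges for all $\sigma>1$ by Rankin--Selberg theory. This use of the exterior square is due to Kim; see also Brumley \cite{Br}.

\subsection{Twists by Dirichlet characters}
For a primitive character $\psi$ modulo $r\ge1$, define
\[
D(s,\psi)=\sum_{m\ge1}\frac{\lambda(m)\psi(m)}{m^s}.
\]
This is $L(s,\Pi\otimes\psi)$ with the Euler factors at $p\mid(r,q_\Pi)$ removed. Since $\Pi$ has no constituent on $\GL_1$, it is entire, and it has polynomial growth in vertical strips. Its functional equation is
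\[
D(s,\psi)=\gamma(s,\psi)\overline D(1-s,\psi),\qquad
\gamma(s,\psi)=\varepsilon_\psi\,q_{\Pi\otimes\psi}^{\frac12-s}\prod_v\frac{L(1-s,\widetilde\Pi_v\otimes\overline\psi_v)}{L(s,\Pi_v\otimes\psi_v)},
\]
where $|\varepsilon_\psi|=1$ and $v$ ranges over $\infty$ and the primes dividing $(r,q_\Pi)$. The function $\gamma(s,\psi)$ is holomorphic for $\re s<1-\theta$ and has modulus $1$ on the critical line.

By \cite{BH}, we have $q_{\Pi\otimes\psi}\le q_\Pi r^4$, and equality holds if $(r,q_\Pi)=1$. Stirling's formula now gives
\begin{equation}\label{gamma}
\gamma(s,\psi)\ll\big(r(1+|\im s|)\big)^{2-4\re s}
\end{equation}
for $-\frac12\le\re s\le\frac12$. If $(r,q_\Pi)=1$, then \eqref{gamma} also holds for $\frac12\le\re s\le\frac{11}{20}$, and
\begin{equation}\label{phase}
\gamma(\tfrac12+it,\psi)=\varepsilon_\psi r^{-4it}\gamma_\pm(t),
\end{equation}
where $\gamma_\pm$ is a smooth function that depends only on $\Pi$ and the sign $\psi(-1)$.

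\section{Preliminary reductions and an approximate functional equation}

Let $\mathcal F(Q)$ be the set of primitive characters whose conductor $q$ satisfies $Q<q\le2Q$ and $(q,q_\Pi)=1$. The proof of Theorem \ref{thm:main} reduces to the following dyadic version.

\begin{theorem}\label{thm:dyadic}
If $I\subseteq[-1,1]$ is an interval of length $h\ge1/(2\log Q)$, then
\[
\sum_{\chi\in\mathcal F(Q)}\frac1h\int_I|D(\tfrac12+it,\chi)|^2dt=3c_\Pi Q^2(\log Q)^\kappa\Big(1+O\Big(\frac1{\sqrt{h\log Q}}+\frac{\log\log Q}{\sqrt{\log Q}}\Big)\Big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:dyadic} to $\mathcal F(Q/2^j)$ for each $j\ge1$ with $2^j\le\sqrt Q$. We have $(\log(Q/2^j))^\kappa=(\log Q)^\kappa+O(j(\log Q)^{\kappa-1})$ and $\sum_{j\ge1}3\cdot4^{-j}=1$, so these families give the stated main term and error term. The remaining moduli are at most $2\sqrt Q$. They contribute $O(Q(\log Q)^7)$ by Proposition \ref{prop:hybrid} below.
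\end{proof}

Let $\widetilde V(z)=\int_0^\infty V(x)x^{z-1}dx$. This extends to an odd meromorphic function whose only pole is at $z=0$, with residue $1$, and it decays rapidly in vertical strips. We use the functional equation in the manner of Ramachandra \cite{Ra}, so that the Dirichlet polynomials that arise do not depend on the conductor.

\begin{lemma}\label{lem:AFE}
Let $\psi$ be primitive, $\re s=\frac12$ and $X\ge1$. Then
\[
D(s,\psi)=A_X(s,\psi)+I_1(s,\psi)+I_2(s,\psi),
\]
where
\begin{align*}
I_1(s,\psi)&=\frac1{2\pi i}\int_{(1)}\gamma(s-z,\psi)\,\overline{A_X}(1-s+z,\psi)\,X^{-z}\widetilde V(z)\,dz,\\
I_2(s,\psi)&=\frac1{2\pi i}\int_{(1)}\gamma(s-z,\psi)\,(\overline D-\overline{A_X})(1-s+z,\psi)\,X^{-z}\widetilde V(z)\,dz.
\end{align*}
\end{lemma}

\begin{proof}
Mellin inversion gives $A_X(s,\psi)=\frac1{2\pi i}\int_{(1)}D(s+z,\psi)X^z\widetilde V(z)\,dz$. Move the contour to $\re z=-1$, which picks up the residue $D(s,\psi)$. Then replace $z$ by $-z$ and apply the functional equation.
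\end{proof}

Section \ref{sec:aux} evaluates the diagonal terms. In Section \ref{sec:LS}, we combine Lemma \ref{lem:AFE} with the large sieve. Theorems \ref{thm:ALS} and \ref{thm:dyadic} are proved in Sections \ref{sec:off} and \ref{sec:final}, respectively.

\section{Auxiliary estimates}\label{sec:aux}

We first compare $|\lambda(m)|^2$ with the Rankin--Selberg coefficients through Schur polynomials, as in \cite[Section 5]{JLTW}.

\begin{lemma}\label{lem:RS}
The limit $a_\Pi$ exists and is positive. For $x\ge2$, we have
\begin{gather}
\sum_{m\le x}|\lambda(m)|^2\ll x(\log x)^{\kappa-1},\label{RSupper}\\
\sum_{m\ge1}\frac{|\lambda(m)|^2g(mq_\Pi)}mV\Big(\frac mx\Big)^2=\frac{a_\Pi}{\kappa!}(\log x)^\kappa+O((\log x)^{\kappa-1}).\label{RSmain}
\end{gather}
\end{lemma}

\begin{proof}
Let $w(m)$ be either $1$ or $g(mq_\Pi)/g(q_\Pi)$. Then $w$ is positive and multiplicative, and $w(p^a)=1+O(1/p)$. Write
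\[
Z(s)=\sum_{m\ge1}|\lambda(m)|^2w(m)m^{-s}=\prod_pZ_p(s).
\]
Suppose that $\re s\ge\frac9{10}$, and put $\delta=\frac9{10}-2\theta>0$. By \eqref{LRS}, each $Z_p(s)$ is holomorphic and bounded in this region, and $L_p(s)^{-1}\ll1$.

Let $p\notin S$, and let $\nu$ be a partition of $a$ with at least two parts. The polynomial $s_\nu$ in four variables is a sum of $O(a^6)$ monomials of degree $a$, each involving at least two distinct variables. Therefore
\[
s_\nu(\alpha_1(p),\dots,\alpha_4(p))\ll a^6M_p\,p^{(a-2)\theta}.
\]
Comparing $Z_p(s)$ with \eqref{cauchy}, we find that
\[
Z_p(s)L_p(s)^{-1}=1+O\big(p^{-1-\delta}+M_p^2p^{-9/5}\big).
\]
By \eqref{mahler}, the quotient $Z(s)/L^S(s,\Pi\times\widetilde\Pi)$ is an Euler product that converges absolutely and uniformly for $\re s\ge\frac9{10}$. Its factors are positive at $s=1$. Hence $Z(s)$ continues to this region with polynomial growth, and its only pole is at $s=1$, of order exactly $\kappa$. Both estimates follow by Mellin inversion, with the weights $V(m/2x)$ and $V(m/x)^2$, respectively.
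\end{proof}

\begin{lemma}\label{lem:count}
If $k\ge1$, $y\ge2$ and $\epsilon>0$, then
\[
\sum_{\substack{q\le y\\(q,k)=1}}\phi^*(q)=\frac{g(k)y^2}{2\zeta(2)^2}+O_\epsilon(k^\epsilon y^{1+\epsilon}).
\]
\end{lemma}

\begin{proof}
We have $\phi^*(q)=\sum_{ab=q}(\mu*\mu)(a)\,b$. The sum of the integers $b\le y/a$ that are prime to $k$ is $\frac{\phi(k)}{2k}(y/a)^2+O_\epsilon(k^\epsilon y/a)$. Now sum over $a\le y$ with $(a,k)=1$, and complete the sum in the main term.
\end{proof}

\section{Large-sieve estimates}\label{sec:LS}

We recall the large sieve and Gallagher's hybrid form of it; see \cite[Theorem 7.13]{IK} and \cite{Ga}.

\begin{lemma}\label{lem:LS}
For $R,T,M\ge1$ and complex numbers $b_m$, we have
\begin{gather*}
\sum_{r\le R}\ \sums_{\psi\bmod r}\Big|\sum_{m\le M}b_m\psi(m)\Big|^2\ll(R^2+M)\sum_{m\le M}|b_m|^2,\\
\sum_{r\le R}\ \sums_{\psi\bmod r}\int_{-T}^T\Big|\sum_{m\le M}b_m\psi(m)m^{-it}\Big|^2dt\ll(R^2T+M)\sum_{m\le M}|b_m|^2.
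\end{gather*}
\end{lemma}

The first consequence is a hybrid version of \eqref{jltw}. The exponent of $T$ will matter in Section \ref{sec:off}.

\begin{proposition}\label{prop:hybrid}
If $R,T\ge1$, then
\[
\sum_{r\le R}\ \sums_{\psi\bmod r}\int_{-T}^T|D(\tfrac12+it,\psi)|^2dt\ll(RT)^2(\log2RT)^6.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:AFE} with $X=(2RT)^2$. By Lemma \ref{lem:LS} and \eqref{RSupper}, the polynomial $A_X$ contributes $O(X(\log X)^\kappa)$.

In $I_1$, move the contour to $\re z=1/\log X$. On this line, \eqref{gamma} gives $\gamma(s-z,\psi)X^{-z}\ll(1+|z|)^4$, and the integral of $(1+|z|)^4|\widetilde V(z)|$ is $O(\log X)$. By Minkowski's inequality and Lemma \ref{lem:LS}, the contribution of $I_1$ is $O(X(\log X)^{\kappa+2})$.

In $I_2$, we have $\gamma(s-z,\psi)X^{-z}\ll X(1+|z|)^4$. The series is supported on $m\ge X/2$, and its terms are at most $|\lambda(m)|m^{-3/2}$ in modulus. The terms with $M\le m<2M$ therefore contribute
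\begin{equation}\label{tail}
\ll X^2M\sum_{M\le m<2M}\frac{|\lambda(m)|^2}{m^3}\ll\frac{X^2}M(\log M)^{\kappa-1}.
\end{equation}
Summing the square roots of these bounds over dyadic $M\ge X/2$, we see that $I_2$ contributes $O(X(\log X)^{\kappa-1})$. The result follows because $\kappa\le4$.
\end{proof}

When the conductor is confined to a dyadic range, we can move the contour further.

\begin{proposition}\label{prop:AFE}
Let $s=\frac12+it$ with $|t|\le1$, and let $N=Q^2e^{-J}$ with $1\le J\le\log Q$. Then
\[
\sum_{\chi\in\mathcal F(Q)}\big|D(s,\chi)-A_N(s,\chi)-\gamma(s,\chi)\overline{A_N(s,\chi)}\big|^2\ll JQ^2(\log Q)^{\kappa-1}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:AFE} with $X=Q^2$. As in \eqref{tail}, the integral $I_2$ contributes $O(Q^2(\log Q)^{\kappa-1})$. In $I_1$, move the contour to $\re z=-\frac1{20}$. The residue at $z=0$ is $\gamma(s,\chi)\overline{A_X(s,\chi)}$. On the new line, \eqref{gamma} gives $\gamma(s-z,\chi)X^{-z}\ll X^{-1/20}$, so the new integral contributes
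\[
\ll Q^2X^{-1/10}\sum_{m\le2X}|\lambda(m)|^2m^{-9/10}\ll Q^2(\log Q)^{\kappa-1}.
\]
Finally, we may replace $A_X$ by $A_N$, since Lemma \ref{lem:LS} and \eqref{RSupper} give
\[
\sum_{\chi\in\mathcal F(Q)}|A_X(s,\chi)-A_N(s,\chi)|^2\ll Q^2\sum_{N/2\le m\le2X}\frac{|\lambda(m)|^2}m\ll JQ^2(\log Q)^{\kappa-1}.\qedhere
\]
\end{proof}

Next, we pass from characters to residue classes, which need not be reduced. For $\re s>1$, put
\[
D_c(s;b,d)=\sum_{\substack{m\equiv b\bmod d\\(m,c)=1}}\frac{\lambda(m)}{m^s}.
\]

\begin{proposition}\label{prop:AP}
Each $D_c(s;b,d)$ continues holomorphically to $\re s\ge\frac12$, with polynomial growth. For integers $c,f\ge1$ and real numbers $R,T\ge1$, we have
\[
\sum_{\substack{d\le R\\f\mid d}}d\sum_{\substack{b\bmod d\\f\mid b}}\int_{-T}^T|D_c(\tfrac12+it;b,d)|^2dt\ll c^{1/10}f^{-11/10}(RT)^2(\log2RT)^7.
\]
\end{proposition}

\begin{proof}
Write $k=(b,d)$ and $d=kd'$, so that $f\mid k$. We may assume that $(k,c)=1$, since otherwise the series is zero. For a character $\xi$ modulo $d'$, put
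\[
F(s,\xi)=\sum_{(m,c)=1}\frac{\lambda(km)\xi(m)}{(km)^s}.
\]
Then $D_c(s;b,d)=\phi(d')^{-1}\sum_\xi\overline\xi(b/k)F(s,\xi)$, and so
\begin{equation}\label{parseval}
\sum_{\substack{b\bmod d\\(b,d)=k}}|D_c(s;b,d)|^2=\frac1{\phi(d')}\sum_{\xi\bmod d'}|F(s,\xi)|^2.
\end{equation}

Suppose that $\xi$ is induced by the primitive character $\psi$ modulo $r$, and write $d'=rj$. Comparing Euler products gives $F(s,\xi)=D(s,\psi)\prod_{p\mid cjk}E_p(s)$, where
\[
E_p(s)=\prod_{i=1}^4\Big(1-\frac{\alpha_i(p)\psi(p)}{p^s}\Big)\sum_{\substack{\ell\ge0\\(p^\ell,cj)=1}}\frac{\lambda(p^{a+\ell})\psi(p^\ell)}{p^{(a+\ell)s}},\qquad p^a\,\|\,k.
\]
By \eqref{LRS}, the function $E_p(s)$ is holomorphic and $O((a+1)^3p^{-a/17})$ for $\re s\ge\frac12$. This proves the first assertion. It also shows that, on the critical line,
\[
|F(s,\xi)|^2\ll_\epsilon(cjk)^\epsilon k^{-2/17}|D(s,\psi)|^2.
\]
Note that the factor in front does not depend on $r$.

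We have $d/\phi(d')\ll k\log2R$. Insert these bounds into \eqref{parseval}, and apply Proposition \ref{prop:hybrid} to the sum over $r\le R/(jk)$. The expression to be estimated is
\[
\ll_\epsilon c^\epsilon(RT)^2(\log2RT)^7\sum_{j\ge1}j^{-2+\epsilon}\sum_{f\mid k}k^{-19/17+\epsilon}.
\]
Since $\frac{19}{17}>\frac{11}{10}$, the proposition follows.
\end{proof}

\section{Off-diagonal terms: Proof of Theorem \ref{thm:ALS}}\label{sec:off}

Put $s=\frac12+it$ and $W(u)=V(e^u/N)V(e^{-u}/2)$. The function $W$ has bounded derivatives and is supported where $\frac14\le e^u\le2N$. We have $A_N(s,\chi)=\sum_ma(m)\chi(m)$, where
\[
a(m)=\lambda(m)m^{-s}W(\log m).
\]
If $(mm',q)=1$, then
\[
\sums_{\chi\bmod q}\chi(m)\overline\chi(m')=\sum_{\substack{cd=q\\d\mid m-m'}}\mu(c)\phi(d).
\]
The terms with $m=m'$ give the main term in Theorem \ref{thm:ALS}. Let $\mathcal O$ be the sum of the other terms. When $d\mid m-m'$, the condition $(d,mm')=1$ is the same as $(d,m)=1$. We use the identities
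\[
\mathbf 1_{(d,m)=1}=\sum_{f\mid(d,m)}\mu(f),\qquad
\phi(d)\mathbf 1_{(d,q_\Pi)=1}=d\sum_{\ell\mid d}\mu(\ell)\frac{(\ell,q_\Pi)}\ell
\]
to obtain
\begin{equation}\label{O}
\mathcal O=\sum_{\substack{c,f,\ell\ge1\\(c,q_\Pi)=1}}\mu(c)\mu(f)\mu(\ell)\frac{(\ell,q_\Pi)}\ell\,\mathcal T(c,f,\ell),\qquad
\mathcal T(c,f,\ell)=\sum_{[f,\ell]\mid d}d\,\Psi\Big(\frac{cd}Q\Big)B_{c,f}(d),
\end{equation}
where
\[
B_{c,f}(d)=\sum_{\substack{m\equiv m'\bmod d,\ m\ne m'\\f\mid m,\ (mm',c)=1}}a(m)\overline{a(m')}.
\]
Set $E=\exp((\log\log Q)^2)$, so that $N\le Q^2E^{-5}$. We write $\mathcal O=\mathcal O_1+\mathcal O_2$, where $\mathcal O_1$ contains the terms with $\max(c,f,\ell)>E$.

\subsection{The estimate for $\mathcal O_1$}
Let $f$ be squarefree and $f\mid d$. Restoring the terms with $m=m'$ gives
\[
|B_{c,f}(d)|\le\sum_{\substack{b\bmod d\\f\mid b}}\Big|\sum_{\substack{m\equiv b\bmod d\\(m,c)=1}}a(m)\Big|^2+\sum_{f\mid m}|a(m)|^2.
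\]
By \eqref{LRS}, we have $\sum_{j\ge1}|\lambda(p^j)|^2p^{-j}\ll p^{-2/17}$. Multiplicativity and \eqref{RSupper} then show that the last sum is $O(f^{-1/10}(\log Q)^\kappa)$.

The Fourier transform of $W$ at $\tau$ is $O((1+|\tau|)^{-4}\log Q)$. We apply Mellin inversion, move the contour to the critical line, and use the Cauchy--Schwarz inequality to get
\[
\Big|\sum_{\substack{m\equiv b\bmod d\\(m,c)=1}}a(m)\Big|^2\ll(\log Q)^2\int_{\mathbb R}\frac{|D_c(s+i\tau;b,d)|^2}{(1+|\tau|)^4}\,d\tau.
\]
Proposition \ref{prop:AP} now yields
\begin{equation}\label{apriori}
\sum_{\substack{d\le3Q/c\\f\mid d}}d\,|B_{c,f}(d)|\ll c^{-19/10}f^{-11/10}Q^2(\log Q)^9.
\end{equation}
Since $\sum_{\ell\mid d}(\ell,q_\Pi)/\ell\ll\log Q$, the terms of \eqref{O} with $c>E$ or $f>E$ contribute
\[
\ll\|\Psi\|E^{-1/10}Q^2(\log Q)^{10}.
\]

It remains to treat the terms with $\ell>E$. Let $K=A+10$ and $\eta=K/\log\log Q$. An integer $d\le3Q$ has $O(\log Q)$ prime factors, so
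\[
\sum_{p\mid d}p^{\eta-1}\ll e^K\sum_{p\le\log Q}\frac1p+(\log Q)^\eta\ll_A\log\log\log Q.
\]
Consequently,
\[
\sum_{\substack{\ell\mid d\\\ell>E}}\frac{\mu(\ell)^2}\ell\le E^{-\eta}\prod_{p\mid d}(1+p^{\eta-1})\ll_A(\log Q)^{1-K}.
\]
Combining this with \eqref{apriori}, we conclude that
\begin{equation}\label{O1}
\mathcal O_1\ll_A\|\Psi\|Q^2(\log Q)^{-A}.
\end{equation}

\subsection{The estimate for $\mathcal O_2$}
Fix $c,f,\ell\le E$ and put $k=[f,\ell]$. In $\mathcal T(c,f,\ell)$, we replace $d$ by the complementary divisor $r=|m-m'|/d$. The conditions $k\mid d$ and $d\mid m-m'$ become $kr\mid m-m'$. The supports of $\Psi$ and $W$ force $r\le4cN/Q$.

Let $\Psi_1(x)=|x|\Psi(|x|)$, and define
\[
U_r(u,v)=W(u)W(v)\Psi_1\Big(\frac{e^u-e^v}{H}\Big),\qquad H=\frac{rQ}c.
\]
Since $\Psi_1$ vanishes near $0$, the condition $m\ne m'$ may be dropped, and
\begin{equation}\label{switched}
\mathcal T(c,f,\ell)=\frac Qc\sum_{r\le4cN/Q}\ \sum_{\substack{b\bmod kr\\f\mid b}}\ \sum_{\substack{m\equiv m'\equiv b\bmod kr\\(mm',c)=1}}\frac{\lambda(m)\overline{\lambda(m')}}{m^s(m')^{\bar s}}U_r(\log m,\log m').
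\end{equation}
Write $\widehat U_r(\tau_1,\tau_2)=\iint U_r(u,v)e^{i\tau_1u-i\tau_2v}du\,dv$. By Mellin inversion in both variables, the innermost sum in \eqref{switched} equals
\begin{equation}\label{double}
\frac1{4\pi^2}\iint_{\mathbb R^2}\widehat U_r(\tau_1,\tau_2)\,D_c(s+i\tau_1;b,kr)\,\overline{D_c(s+i\tau_2;b,kr)}\,d\tau_1\,d\tau_2.
\end{equation}
No pole is crossed in moving to the critical line, by Proposition \ref{prop:AP}.

Suppose that $R\le r<2R$ with $1\le R\le4cN/Q$, and put $T=1+cN/(RQ)$. We claim that, for $j\in\{0,2\}$ and $n\in\{0,1,3\}$,
\begin{equation}\label{derivs}
\iint|\partial_u^n(\partial_u+\partial_v)^jU_r(u,v)|\,du\,dv\ll\|\Psi\|\,T^{\max(n-1,0)}(\log Q)^2.
\end{equation}
The operator $\partial_u+\partial_v$ replaces $\Psi_1(x)$ by $x\Psi_1'(x)$, so the integrand is $O(\|\Psi\|(1+e^u/H)^n)$. The part of the support with $e^u\le6H$ has area $O((\log Q)^2)$. If $e^u>6H$, then the inequality $|e^u-e^v|\le3H$ confines $v$ to an interval of length $O(He^{-u})$. Since $e^u/H\le2T$ on the support, \eqref{derivs} follows.

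The same estimate holds with $\partial_v^n$ in place of $\partial_u^n$. Integration by parts therefore gives
\[
\widehat U_r(\tau_1,\tau_2)\ll\frac{\|\Psi\|(\log Q)^2}{(1+|\tau_1-\tau_2|)^2\,(1+|\tau_i|)\,(1+|\tau_i|/T)^2}
\]
for both $i=1$ and $i=2$. By the inequality $2|xy|\le|x|^2+|y|^2$, the expression \eqref{double} is
\[
\ll\|\Psi\|(\log Q)^2\int_{\mathbb R}\frac{|D_c(s+i\tau;b,kr)|^2}{(1+|\tau|)(1+|\tau|/T)^2}\,d\tau.
\]

The moduli $kr$ are distinct and lie in $[kR,2kR)$. Hence Proposition \ref{prop:AP} shows that, for every $Y\ge1$,
\[
\sum_{R\le r<2R}\ \sum_{\substack{b\bmod kr\\f\mid b}}\int_{-Y}^Y|D_c(s+i\tau;b,kr)|^2d\tau\ll c^{1/10}kRY^2(\log QY)^7.
\]
We sum over dyadic $Y$ and use $RT\ll cN/Q$. The terms of \eqref{switched} with $R\le r<2R$ contribute
\[
\ll\|\Psi\|\,\frac Qc\,c^{1/10}kRT(\log Q)^9\ll\|\Psi\|\,c^{1/10}kN(\log Q)^9.
\]
There are $O(\log Q)$ dyadic values of $R$, and $k\le f\ell$. Therefore
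\begin{equation}\label{O2}
\mathcal O_2\ll\|\Psi\|N(\log Q)^{10}\sum_{c,f,\ell\le E}c^{1/10}f\ll\|\Psi\|E^{41/10}N(\log Q)^{10}.
\end{equation}

\subsection{Completing the proof}
Since $N\le Q^2E^{-5}$, and $E$ exceeds every fixed power of $\log Q$, the bounds \eqref{O1} and \eqref{O2} give $\mathcal O\ll_A\|\Psi\|Q^2(\log Q)^{-A}$. This proves Theorem \ref{thm:ALS}.\qed

\section{Proofs of Theorem \ref{thm:dyadic} and Corollary \ref{cor:point}}\label{sec:final}

We choose
\[
J=\frac1{4h}+5(\log\log Q)^2,\qquad N=Q^2e^{-J}.
\]
Since $h\ge1/(2\log Q)$ and $Q$ is large, we have $J\le\log Q$. For $s=\frac12+it$ with $|t|\le1$, define
\[
S_1(t)=\sum_{\chi\in\mathcal F(Q)}|A_N(s,\chi)|^2,\qquad S_2(t)=\sum_{\chi\in\mathcal F(Q)}\overline{\gamma(s,\chi)}A_N(s,\chi)^2.
\]
Lemma \ref{lem:LS} and \eqref{RSupper} give $S_1(t)\ll Q^2(\log Q)^\kappa$. By Proposition \ref{prop:AFE} and the Cauchy--Schwarz inequality,
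\begin{equation}\label{split}
\sum_{\chi\in\mathcal F(Q)}|D(s,\chi)|^2=2S_1(t)+2\re S_2(t)+O\big(J^{1/2}Q^2(\log Q)^{\kappa-1/2}\big).
\end{equation}

\subsection{The sum $S_1$}
Choose smooth functions $\Psi_\pm$ with values in $[0,1]$ such that $\Psi_-\le\mathbf 1_{(1,2]}\le\Psi_+$, with equality except within $1/\log Q$ of the endpoints, and $\|\Psi_\pm\|\ll(\log Q)^5$. For $m\le2N$, Lemma \ref{lem:count} gives
\[
\sum_{(q,mq_\Pi)=1}\Psi_\pm\Big(\frac qQ\Big)\phi^*(q)=\frac{3g(mq_\Pi)Q^2}{2\zeta(2)^2}\Big(1+O\Big(\frac1{\log Q}\Big)\Big)+O(Q^{3/2}).
\]
We apply Theorem \ref{thm:ALS} with $A=5$ to both functions, and evaluate the sum over $m$ by \eqref{RSmain}. Since $\log N=2\log Q-J$, we obtain
\begin{equation}\label{S1}
2S_1(t)=3c_\Pi Q^2(\log Q)^\kappa+O\big(JQ^2(\log Q)^{\kappa-1}\big).
\end{equation}

\subsection{The average of $S_2$}
For $\chi\in\mathcal F(Q)$ of conductor $q$, put
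\[
G_\chi(t)=-i\int_0^\infty q^{4(it-u)}A_N(\tfrac12+it-u,\chi)^2\,du.
\]
If $m,m'\le2N$, then $y=q^4/(mm')$ exceeds $1$, and $-i\int_0^\infty y^{it-u}du=y^{it}/(i\log y)$. Expanding the square, we see that the integral converges and that
\[
G_\chi'(t)=q^{4it}A_N(\tfrac12+it,\chi)^2.
\]
By Lemma \ref{lem:LS} and \eqref{RSupper}, we have, uniformly in $t$,
\begin{align*}
\sum_{\chi\in\mathcal F(Q)}|G_\chi(t)|&\ll Q^2\sum_{m\le2N}\frac{|\lambda(m)|^2}m\int_0^\infty\Big(\frac m{Q^2}\Big)^{2u}du\\
&\ll Q^2\sum_{m\le2N}\frac{|\lambda(m)|^2}{m\log(Q^2/m)}\ll Q^2(\log Q)^{\kappa-1}\log\frac{4\log Q}J.
\end{align*}
By \eqref{phase}, the term of $S_2(t)$ indexed by $\chi$ is $\overline{\varepsilon_\chi\gamma_\pm(t)}\,G_\chi'(t)$. We integrate by parts over $I$ and use $1+1/h\ll J$ to find that
\begin{equation}\label{S2}
\frac1h\int_IS_2(t)\,dt\ll JQ^2(\log Q)^{\kappa-1}\log\frac{4\log Q}J\ll J^{1/2}Q^2(\log Q)^{\kappa-1/2}.
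\end{equation}

\subsection{Completing the proofs}
\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
Average \eqref{split} over $I$, and insert \eqref{S1} and \eqref{S2}. The relative error is
\[
\ll\Big(\frac J{\log Q}\Big)^{1/2}\ll\frac1{\sqrt{h\log Q}}+\frac{\log\log Q}{\sqrt{\log Q}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
Take $h=1$ in the definition of $J$. Since $|S_2(t)|\le S_1(t)$, the estimates \eqref{split} and \eqref{S1} give
\[
\sum_{\chi\in\mathcal F(Q)}|L(\tfrac12+it,\Pi\otimes\chi)|^2\le(6+o(1))c_\Pi Q^2(\log Q)^\kappa
\]
uniformly for $|t|\le1$. The corollary follows on summing over the families $\mathcal F(Q/2^j)$ with $j\ge1$.
\end{proof}

\end{document}
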